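# The Dales–Żelazko conjecture is false, but holds for all Beurling algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dales and Żelazko conjectured that a unital Banach algebra is finite-dimensional if all its maximal left ideals are finitely generated, or even singly generated. We disprove both forms in ZFC. There is an infinite-dimensional, simple, unital, norm-closed algebra of operators on a separable Hilbert space in which every maximal left ideal is principal. In the other direction, we prove the conjecture for every weighted group algebra $\ell^1(G,\omega)$, which settles a problem left open by White.

## 1. Introduction

All algebras are complex. A left ideal $J$ of a unital algebra $A$ is *finitely generated* if $J=Aa_1+\dots+Aa_m$ for some $a_1,\dots,a_m$. No closure is taken.

Sinclair and Tullo [ST] proved that a Banach algebra is finite-dimensional if all its closed left ideals are finitely generated. Dales and Żelazko [DZ] proposed the following strengthening.

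**Conjecture.** *If every maximal left ideal of a unital Banach algebra $A$ is finitely (or even singly) generated, then $A$ is finite-dimensional.*

The conjecture was known for:

- commutative algebras (Ferreira and Tomassini [FT]; see also [DZ]);
- C\*-algebras (Blecher and Kania [BK]);
- $B(E)$ for many Banach spaces $E$ [DKKKL], including all reflexive spaces [W2, Corollary 2.2.7];
- group algebras $\ell^1(G)$, Beurling algebras $\ell^1(G,\omega)$ with certain weights, and weighted measure algebras of non-discrete groups (White [W1]);
- $\ell^1(G,\omega)$ with an arbitrary weight, when $G$ is virtually soluble or virtually free (White [W3]).

Our main result is a counterexample.

**Theorem A.** *Let $C$ be a unital, separable, simple, infinite-dimensional C\*-algebra of real rank zero, for example the CAR algebra $\bigotimes_{1}^{\infty}M_2$. There is a norm-closed algebra $A$ of operators on a separable Hilbert space, containing a unital copy of $C$, such that:*

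1. *every maximal left ideal of $A$ equals $Ag$ for a single element $g\in A$;*
2. *$M\mapsto M\cap C$ is a bijection from the maximal left ideals of $A$ onto those of $C$;*
3. *$A$ is simple.*

It follows that every separable operator algebra embeds isometrically in a counterexample (Corollary 4.2).

A *weight* on a group $G$ is a submultiplicative function $\omega:G\to[1,\infty)$ with $\omega(e)=1$. The conjecture for general $\ell^1(G,\omega)$ was left open in [W1, §6] and [W3]. The latter paper shows that it cannot be proved using ideals of finite codimension alone, for instance when $G$ is the Grigorchuk group and $\omega(g)=2^{|g|}$. We settle this case completely.

**Theorem B.** *For every infinite group $G$ and every weight $\omega$ on $G$, the algebra $\ell^1(G,\omega)$ has a maximal left ideal that is not finitely generated.*

Together with the non-discrete case [W1, §3], this proves the conjecture for the weighted measure algebras of all locally compact groups.

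**Method and credit.** The proof of Theorem A borrows a device from Tanaka's ZFC counterexample to Naimark's problem [T]. He adjoins to the CAR algebra unitaries consisting of a sum of "shell" terms and a rank-one term, and shows that the shell relations control the representations of the resulting C\*-algebra. Our unitaries $u_i$ and Proposition 3.1 adapt this idea, and we give full proofs.

By [BK], no C\*-algebra can be a counterexample. We arrange the irreducible representations of $C$ in infinite one-way chains, link each to its successor, and pass to a triangular subalgebra. In that subalgebra each linking unitary loses its inverse and generates a maximal left ideal (Proposition 2.2). We then show that all maximal left ideals arise in this way, up to right multiplication by unitaries of $C$ (Proposition 3.2).

Theorem B is proved in Section 5, independently of the rest.

## 2. The construction

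Fix $C$ as in Theorem A. Representations of C\*-algebras are unital \*-representations. Besides basic C\*-algebra theory [M], we use the following facts.

- **(F1)** The algebra $C$ is not of type I, so it has uncountably many inequivalent irreducible representations (Glimm [G]). Each acts on a separable, infinite-dimensional space.
- **(F2)** In an irreducible representation of $C$, the unitary group of $C$ acts transitively on unit vectors (Kadison transitivity). The maximal left ideals of $C$ are the left kernels $\mathcal L_\varphi=\{c:\varphi(c^*c)=0\}$ of the pure states $\varphi$, and $\ker\varphi=\mathcal L_\varphi+\mathcal L_\varphi^*$. See [M, Chapter 5].
- **(F3)** Every hereditary C\*-subalgebra of $C$ has an increasing sequence of projections as an approximate unit (Brown and Pedersen [BP]).
- **(F4)** For pure states $\varphi,\psi$ of $C$ there is an approximately inner automorphism $\alpha$ with $\psi\circ\alpha=\varphi$ (Kishimoto, Ozawa and Sakai [KOS]).

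By (F1), we can index a complete set of pairwise inequivalent irreducible representations of $C$ as
$$(\rho_i,H_i)_{i\in I},\qquad I=\Lambda\times\{0,1,2,\dots\},$$
for some set $\Lambda$. For $i=(t,n)$ put $i^+=(t,n+1)$. Choose a unit vector $\xi_i\in H_i$, and let $\varphi_i(c)=\langle\rho_i(c)\xi_i,\xi_i\rangle$ be the corresponding pure state.

**Lemma 2.1.** *For each $i\in I$ there are projections $1=p_{i,0}\ge p_{i,1}\ge\cdots$ and partial isometries $v_{i,k}$ $(k\ge0)$ in $C$ such that*
$$\varphi_i(p_{i,k})=1,\qquad \lim_k\|p_{i,k}\,c\,p_{i,k}-\varphi_i(c)p_{i,k}\|=0\quad(c\in C),\tag{1}$$
$$v_{i,k}^*v_{i,k}=p_{i,k}-p_{i,k+1},\qquad v_{i,k}v_{i,k}^*=p_{i^+,k}-p_{i^+,k+1}.\tag{2}$$

*Proof.* Fix a pure state $\varphi$. By (F3), $\mathcal L_\varphi\cap\mathcal L_\varphi^*$ has an increasing approximate unit of projections $(q_k)_{k\geq1}$. Put $p_0=1$ and $p_k=1-q_k$, so that $\varphi(p_k)=1$.

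For $x\in\mathcal L_\varphi$ we have $x^*x\in\mathcal L_\varphi\cap\mathcal L_\varphi^*$, so $\|xp_k\|^2=\|p_kx^*xp_k\|\to0$. Since $c-\varphi(c)1\in\mathcal L_\varphi+\mathcal L_\varphi^*$, it follows that $\|p_kcp_k-\varphi(c)p_k\|\to0$ for all $c\in C$.

By (F4), choose approximately inner automorphisms $\alpha_i$ with $\varphi_i\circ\alpha_i=\varphi$, and put $p_{i,k}=\alpha_i(p_k)$. Then (1) holds.

Projections at distance less than $1$ are equivalent, so an approximately inner automorphism sends each projection to an equivalent one. Thus $p_{i,k}-p_{i,k+1}$ is equivalent to $p_k-p_{k+1}$ for every $i$. This gives (2). ∎

### Notation for representations of $C$

Let $\sigma$ be a representation of $C$ on $K$. Define elements of $\sigma(C)''$ by the strong limits
$$E_i^\sigma=\lim_k\sigma(p_{i,k}),\qquad V_i^\sigma=\sum_{k\ge0}\sigma(v_{i,k}).$$
Then $E_i^\sigma$ is a projection. By (2), $V_i^\sigma$ is a partial isometry with initial projection $1-E_i^\sigma$ and final projection $1-E_{i^+}^\sigma$.

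Put $L_i=E_i^\sigma K$ and $K_i=\overline{\operatorname{span}}\,\sigma(C)L_i$. By (1), we have $E_i^\sigma\sigma(c)E_i^\sigma=\varphi_i(c)E_i^\sigma$. Hence the formula
$$U_i(\rho_i(c)\xi_i\otimes\zeta)=\sigma(c)\zeta\qquad(c\in C,\ \zeta\in L_i)\tag{3}$$
preserves inner products. It defines a unitary $U_i:H_i\otimes L_i\to K_i$ that intertwines $\rho_i\otimes1$ with $\sigma|_{K_i}$.

The subspaces $K_i$ have the following properties.

- They are mutually orthogonal, because the $\rho_i$ are irreducible and inequivalent.
- The projection $Z_i$ onto $K_i$ lies in $\sigma(C)''$, because $K_i$ is invariant under $\sigma(C)'$.
- Every irreducible subrepresentation of $\sigma$ lies in some $K_i$. Indeed, it is a copy of some $\rho_i$, and by (1) the vector corresponding to $\xi_i$ lies in $L_i$.

### The algebras $D$ and $A$

Put
$$H^t=\bigoplus_{n\ge0}H_{t,n},\qquad H=\bigoplus_{t\in\Lambda}H^t,\qquad N_n=\bigoplus_{t\in\Lambda,\ m\ge n}H_{t,m}.$$
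Let $P_i$ be the projection of $H$ onto $H_i$. Identify $C$ with its image under $\bigoplus_i\rho_i$, and write $E_i,V_i$ for the operators above in this representation. They commute with every $P_j$.

Applying (3) with $\sigma=\rho_j$ shows that $\rho_j$ contains $\dim(E_iH_j)$ orthogonal copies of $\rho_i$. Also $E_i\xi_i=\xi_i$. Therefore $E_i$ is the rank-one projection onto $\mathbb C\xi_i$.

Write $\eta\xi^*$ for the operator $\zeta\mapsto\langle\zeta,\xi\rangle\eta$. By the preceding paragraph,
$$u_i=V_i+\xi_{i^+}\xi_i^*$$
is a unitary on $H$. For all $k$ it satisfies
$$u_i(1-p_{i,k})=\sum_{l<k}v_{i,l},\qquad u_ip_{i,k}u_i^*=p_{i^+,k}.\tag{4}$$
The first identity is immediate from the definition. The second follows by multiplying the first by its adjoint.

Now define
$$D=C^*\big(C\cup\{u_i:i\in I\}\big),\qquad A=\{a\in D: aN_n\subseteq N_n\text{ for all }n\}.$$
Then $A$ is a closed unital subalgebra of $D$ containing $C$ and every $u_i$. In particular, it is an infinite-dimensional Banach algebra.

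Each $H^t$ reduces $D$. For $i=(t,n)$, the algebra $A$ therefore acts on the quotient $(N_n\cap H^t)/(N_{n+1}\cap H^t)\cong H_i$. This action is the contractive unital homomorphism
$$\pi_i:A\to B(H_i),\qquad \pi_i(a)=P_ia|_{H_i},$$
which extends $\rho_i$. For a unit vector $\xi\in H_i$ put
$$M_i(\xi)=\{a\in A:\pi_i(a)\xi=0\}.$$

**Proposition 2.2.** *Each $M_i(\xi)$ is a maximal left ideal of $A$, and $M_i(\xi)=Au_iw$ for some unitary $w\in C$.*

*Proof.* By (F2), $H_i$ is an algebraically simple $C$-module, and hence a simple $A$-module. So $M_i(\xi)$ is maximal.

Choose a unitary $w\in C$ with $\rho_i(w)\xi=\xi_i$. Then $M_i(\xi)=M_i(\xi_i)w$, so it suffices to show that $M_i(\xi_i)=Au_i$.

Since $u_i\xi_i=\xi_{i^+}\perp H_i$, we have $Au_i\subseteq M_i(\xi_i)$.

Conversely, let $i=(t,n)$ and $a\in M_i(\xi_i)$. Then $a\xi_i\in N_{n+1}$. Consider the element
$$au_i^*=aV_i^*+(a\xi_i)\xi_{i^+}^*$$
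of $D$. The first summand leaves every $N_m$ invariant, because $V_i^*$ commutes with all the $P_j$. The second summand has range in $N_{n+1}$ and vanishes on $N_{n+2}$, so it also leaves every $N_m$ invariant. Thus $au_i^*\in A$, and $a=(au_i^*)u_i\in Au_i$. ∎

## 3. There are no other maximal left ideals

We first describe the representations of $D$. For such a representation $\sigma$ on $K$, we use the notation of Section 2 for $\sigma|_C$, and put
$$K^t=\bigoplus_nK_{t,n},\qquad K^\circ=K\ominus\bigoplus_tK^t.$$

**Proposition 3.1.** *The subspaces $K^t$ and $K^\circ$ reduce $\sigma(D)$. Moreover:*

*(a) With $L=L_{t,0}$, there is a unitary $H^t\otimes L\to K^t$ which maps each $H_{t,n}\otimes L$ onto $K_{t,n}$ and intertwines $d|_{H^t}\otimes1$ with $\sigma(d)$ for all $d\in D$.*

*(b) Every closed $\sigma(C)$-invariant subspace of $K^\circ$ reduces $\sigma(D)$.*

*(c) If $\sigma$ is irreducible, then $K^\circ=0$.*

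*Proof.* Apply $\sigma$ to (4) and let $k\to\infty$. This gives
$$\sigma(u_i)(1-E_i^\sigma)=V_i^\sigma,\qquad \sigma(u_i)E_i^\sigma\sigma(u_i)^*=E_{i^+}^\sigma.\tag{5}$$

(a) We may assume $L\neq0$, since otherwise $K^t=0$ by (5). Let $w_0$ be the identity on $L$, and put $w_{n+1}=\sigma(u_{t,n})w_n$. By (5), $w_n$ maps $L$ unitarily onto $L_{t,n}$. Hence
$$U=\bigoplus_nU_{t,n}(1\otimes w_n):H^t\otimes L\to K$$
is an isometry with range $K^t$, and it maps $H_{t,n}\otimes L$ onto $K_{t,n}$.

Put $\sigma'(d)=d|_{H^t}\otimes1$. By (3), $U\sigma'(c)=\sigma(c)U$ for $c\in C$. Taking strong limits gives
$$UE_i^{\sigma'}=E_i^\sigma U,\qquad UV_i^{\sigma'}=V_i^\sigma U\qquad(i\in I).$$
By (5), applied to both $\sigma$ and $\sigma'$, the operators $U\sigma'(u_i)$ and $\sigma(u_i)U$ therefore agree on the kernel of $E_i^{\sigma'}$.

The range of $E_i^{\sigma'}$ is zero unless $i=(t,n)$ for some $n$, in which case it is $\xi_i\otimes L$. In that case, for $\zeta\in L$,
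$$U\sigma'(u_i)(\xi_i\otimes\zeta)=U(\xi_{i^+}\otimes\zeta)=w_{n+1}\zeta=\sigma(u_i)w_n\zeta=\sigma(u_i)U(\xi_i\otimes\zeta).$$
So $U\sigma'(u_i)=\sigma(u_i)U$ for all $i$. As $u_i$ is unitary, the same identity holds for $u_i^*$, and hence for every element of $D$.

This proves (a). It also shows that each $K^t$ reduces $\sigma(D)$, and therefore so does $K^\circ$.

(b) Every $E_i^\sigma$ vanishes on $K^\circ$. By (5), the operators $\sigma(u_i)$ and $\sigma(u_i)^*$ agree on $K^\circ$ with $V_i^\sigma$ and $(V_i^\sigma)^*$. These lie in $\sigma(C)''$, so they preserve every closed $\sigma(C)$-invariant subspace.

(c) Suppose that $\sigma$ is irreducible and $K^\circ\ne0$. Then $K^\circ=K$, and $\sigma|_C$ is irreducible by (b). But an irreducible subrepresentation of $\sigma|_C$ lies in some $K_i$, which is orthogonal to $K^\circ$. This is a contradiction. ∎

**Proposition 3.2.** *Every proper left ideal $J$ of $A$ is contained in some $M_i(\xi)$.*

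*Proof.* No element of $J$ is invertible in $A$, so $\operatorname{dist}(1,J)=1$. By Hahn–Banach there is $f\in D^*$ with $\|f\|=f(1)=1$ and $f|_J=0$. Thus $f$ is a state of $D$.

For any state $f$ of $D$ vanishing on $J$, let $(\sigma,K,\eta)$ be its GNS triple, and let $Q$ be the projection onto $\overline{\sigma(J)\eta}$. Since $CJ\subseteq J$ and $f|_J=0$, we have
$$Q\in\sigma(C)',\qquad Q\eta=0,\qquad Q\sigma(a)\eta=\sigma(a)\eta\quad(a\in J).\tag{6}$$

*Step 1: we can choose $f$ so that $\eta\notin K^\circ$.*

Suppose that our first choice has $\eta\in K^\circ$. Then $QK\subseteq K^\circ$, so $Q$ commutes with $\sigma(D)$ by Proposition 3.1(b). For $a\in J$, (6) gives
$$\sigma(a)\eta=Q\sigma(a)\eta=\sigma(a)Q\eta=0.$$
So the set of states $f'$ of $D$ satisfying $f'(a^*a)=0$ for all $a\in J$ is non-empty. It is a weak\*-closed face of the state space, so it contains a pure state by Krein–Milman.

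This pure state vanishes on $J$ by Cauchy–Schwarz. Its GNS representation is irreducible, so it has $K^\circ=0$ by Proposition 3.1(c). We take this state as $f$.

*Step 2: the first non-zero component of $\eta$ is annihilated by $J$.*

Since $\eta\notin K^\circ$, there is $t$ such that $\eta$ has a non-zero component in $K^t$. Let $n$ be least with $Z_{t,n}\eta\ne0$, and put $i=(t,n)$ and $\eta_i=Z_i\eta$. Identify $K^t$ with $H^t\otimes L$ as in Proposition 3.1(a).

Let $a\in J$. The component of $\eta$ in $K^t$ is the sum of $\eta_i$ and a vector in $(N_{n+1}\cap H^t)\otimes L$. The latter subspace is invariant under $\sigma(a)$, so
$$Z_i\sigma(a)\eta=(\pi_i(a)\otimes1)\eta_i.$$
Call this vector $y$.

The projection $Q$ commutes with $Z_i\in\sigma(C)''$. Hence (6) gives $Qy=y$ and $Q\eta_i=0$. The restriction of $Q$ to $K_i=H_i\otimes L$ commutes with $\rho_i(C)\otimes1$. As $\rho_i$ is irreducible, it commutes with all of $B(H_i)\otimes1$. Therefore
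$$y=Qy=(\pi_i(a)\otimes1)Q\eta_i=0.$$

Finally, expand $\eta_i=\sum_\beta x_\beta\otimes\zeta_\beta$ along an orthonormal basis $(\zeta_\beta)$ of $L$. We have shown that $\pi_i(a)x_\beta=0$ for all $\beta$ and all $a\in J$. Some $x_\beta$ is non-zero, and then $J\subseteq M_i(x_\beta/\|x_\beta\|)$. ∎

Propositions 2.2 and 3.2 together disprove the conjecture.

## 4. Proof of Theorem A, and complements

**Lemma 4.1.** *The C\*-algebra $D$ is simple. For each $i$, the map*
$$\Phi_i:D\to B(H_i)/\mathcal K(H_i),\qquad \Phi_i(d)=P_id|_{H_i}+\mathcal K(H_i),$$
*into the Calkin algebra is an injective unital \*-homomorphism. Each $\pi_i$ is isometric on $A$.*

*Proof.* Let $\mathcal J$ be a proper closed ideal of $D$. Since $C$ is simple, it embeds unitally in $D/\mathcal J$. So for each $t$, the state $\varphi_{t,0}$ extends to a state of $D$ vanishing on $\mathcal J$.

The GNS representation of this extension annihilates $\mathcal J$. Its cyclic vector lies in $L_{t,0}$ by (1), so $L_{t,0}\ne0$. By Proposition 3.1(a), $\mathcal J$ acts as zero on $H^t$. As $t$ was arbitrary, $\mathcal J=0$.

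The projection $P_i$ commutes with $C$, and it commutes with each $u_j$ modulo finite-rank operators. It therefore commutes with $D$ modulo compact operators. So $\Phi_i$ is a unital \*-homomorphism, and it is non-zero because $H_i$ is infinite-dimensional. Since $D$ is simple, $\Phi_i$ is isometric. For $a\in A$ we obtain
$$\|a\|=\|\Phi_i(a)\|\le\|\pi_i(a)\|\le\|a\|.\qquad∎$$

*Proof of Theorem A.* By Lemma 4.1, any one $\pi_i$ identifies $A$ with a closed algebra of operators on the separable space $H_i$.

By Propositions 2.2 and 3.2, the maximal left ideals of $A$ are exactly the ideals $M_i(\xi)$, and these are principal. This proves (1).

The intersection $M_i(\xi)\cap C$ is the left kernel of the pure state defined by $\xi$. By (F2), every maximal left ideal of $C$ has this form and determines its pure state. The pure state in turn determines $i$ and the line $\mathbb C\xi$. This proves (2).

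A proper two-sided ideal of $A$ lies in some $M_i(\xi)$. It then annihilates $\pi_i(A)\xi=H_i$, so it is zero by Lemma 4.1. This proves (3). ∎

**Corollary 4.2.** *Every separable norm-closed algebra of Hilbert space operators embeds isometrically in an infinite-dimensional, simple, unital Banach algebra whose maximal left ideals are all principal.*

*Proof.* By infinite amplification, such an algebra embeds isometrically in a separable, unital, infinite-dimensional C\*-subalgebra $C_0$ of the Calkin algebra of $\ell^2$.

In the Calkin algebra, every self-adjoint element is a limit of invertible self-adjoint elements. Also, for every positive $x$ of norm one there is $y$ with $\|y\|\le2$ and $y^*xy=1$.

Given $C_n$, choose countable dense sets of its self-adjoint elements and of its positive norm-one elements. Adjoin the corresponding approximants and elements $y$ to obtain a separable C\*-algebra $C_{n+1}$. Then $C=\overline{\bigcup_nC_n}$ is simple and has real rank zero. Apply Theorem A. ∎

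The hypothesis of the conjecture also turns out not to be left–right symmetric.

**Proposition 4.3.** *The algebra $A$ has a maximal right ideal that is not finitely generated.*

*Proof.* Take $i=(t,0)$ and $\mathcal R=\{a\in A:\pi_i(a)^*\xi_i=0\}$. By (F2), this is a maximal right ideal. Suppose that $\mathcal R=\sum_{j=1}^ma_jA$.

Each $1-p_{i,k}$ lies in $\mathcal R$. By the open mapping theorem, $1-p_{i,k}=\sum_ja_jb_{j,k}$ with $\|b_{j,k}\|\le\kappa$, where $\kappa$ is independent of $k$. Apply $\pi_i$, take adjoints, and let $k\to\infty$. This gives
$$\|\zeta\|\le\kappa\sum_j\|\pi_i(a_j)^*\zeta\|\qquad(\zeta\in H_i\ominus\mathbb C\xi_i).$$
So $\sum_j\pi_i(a_j)\pi_i(a_j)^*$ is Fredholm. Thus $\Phi_i(x)$ is invertible for $x=\sum_ja_ja_j^*$, and $x$ is invertible in $D$ by Lemma 4.1.

However, $H_{t,0}=H^t\ominus(N_1\cap H^t)$ is invariant under each $a_j^*$. Hence $a_j^*\xi_i=\pi_i(a_j)^*\xi_i=0$, and so $x\xi_i=0$. This is a contradiction. ∎

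## 5. Beurling algebras

Fix a group $G$ and a weight $\omega$. For $0\le\theta\le1$, let $B_\theta=\ell^1(G,\omega^\theta)$, with norm $\|\cdot\|_\theta$ and spectral radius $r_\theta$. Thus $B_1=\ell^1(G,\omega)$ and $B_0=\ell^1(G)$. Hölder's inequality gives $\|a\|_\theta\le\|a\|_1^\theta\|a\|_0^{1-\theta}$, and hence
$$r_\theta(a)\le r_1(a)^\theta r_0(a)^{1-\theta}\qquad(a\in B_1).\tag{7}$$

We shall show that finite generation of all maximal left ideals forces $r_1=r_0$ on $B_1$. On the other hand, for infinite $G$, finite generation of the augmentation ideal forces $r_1\ne r_0$.

The dual of $B_1$ is the space $X$ of functions $f$ on $G$ with $\|f\|_*=\sup_g|f(g)|/\omega(g)<\infty$. We use the same notation for $\mathbb C^m$-valued functions, where $|\cdot|$ is the maximum norm.

Suppose that $J=\sum_{j=1}^mB_1*a_j$ is a closed left ideal. The adjoint of the map $(b_j)\mapsto\sum_jb_j*a_j$ is
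$$T:X\to X^m,\qquad (Tf)_j(g)=\sum_{s\in G}a_j(s)f(gs).$$
We have $\ker T=J^\perp$, and $T$ has closed range by the closed range theorem. So there is a constant $\kappa\ge1$ such that
$$\text{for each }f\in X\text{ there is }h\in X\text{ with }Th=Tf\text{ and }\|h\|_*\le\kappa\|Tf\|_*.\tag{8}$$

The next proposition plays the role that Gleason's theorem on analytic structure plays in the commutative case [DZ]. Its proof uses slowly varying cut-offs, as in classical decay estimates for eigenfunctions.

**Proposition 5.1.** *Let $J$ be a proper, closed, finitely generated left ideal of $B_1$. Then there is $\theta\in(0,1)$ such that $J$ generates a proper left ideal of $B_\theta$.*

*Proof.* Take $T$ and $\kappa$ as above. We construct a non-zero $f\in\ker T$ with $|f|\le4\omega^\theta$ for some $\theta<1$.

Put $d(s)=\log\max\{\omega(s),\omega(s^{-1})\}$, so that $|\log\omega(gs)-\log\omega(g)|\le d(s)$. Put
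$$b=\max_j\|a_j\|_0,\qquad \Delta(R)=\max_j\sum_s|a_j(s)|\,\omega(s)\min\{1,d(s)/R\}.$$
By dominated convergence, $\Delta(R)\to0$ as $R\to\infty$. Fix $R$ so large that
$$e^{2R}\ge8,\qquad \Delta(R)+8be^{-R}\le\frac1{4\kappa}.\tag{9}$$

For $k\ge0$, define $\chi_k:G\to[0,1]$ to be $1$ where $\log\omega\le(2k+1)R$, to be $0$ where $\log\omega\ge(2k+2)R$, and to be affine in $\log\omega$ in between. Then $|\chi_k(gs)-\chi_k(g)|\le\min\{1,d(s)/R\}$. Since $|h(gs)|\le\|h\|_*\omega(g)\omega(s)$, it follows that
$$\|T(\chi_kh)-\chi_kTh\|_*\le\Delta(R)\|h\|_*\qquad(h\in X).\tag{10}$$

As $\operatorname{dist}(\delta_e,J)=1$, there is $h_0\in\ker T$ with $h_0(e)=\|h_0\|_*=1$. We construct $h_1,h_2,\ldots\in X$ so that, with $f_k=\sum_{l\le k}\chi_lh_l$,
$$\|h_k\|_*\le4^{-k},\qquad \|Tf_k\|_*\le4^{-k-1}/\kappa.\tag{11}$$
For $k=0$, this follows from (9) and (10).

Let $k\ge1$, and suppose that (11) holds for all smaller indices. By (8), choose $h_k$ with $Th_k=-Tf_{k-1}$ and $\|h_k\|_*\le4^{-k}$. Then
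$$Tf_k=(1-\chi_k)Tf_{k-1}+\big(T(\chi_kh_k)-\chi_kTh_k\big).\tag{12}$$
We have $\omega\le e^{(2l+2)R}$ on the support of $\chi_l$, and $e^{2R}/4\ge2$. Therefore
$$\sup_G|f_{k-1}|\le\sum_{l<k}4^{-l}e^{(2l+2)R}\le8\cdot4^{-k}e^{2kR},$$
and so $\sup_G|Tf_{k-1}|\le8b\,4^{-k}e^{2kR}$.

On the support of $1-\chi_k$ we have $\omega\ge e^{(2k+1)R}$. Hence the first term of (12) has norm at most $8be^{-R}4^{-k}$. The second has norm at most $\Delta(R)4^{-k}$, by (10). Now (9) gives (11), completing the induction.

The series $f=\sum_k\chi_kh_k$ converges in $X$. By (11), we have $Tf=0$ and $|f(e)|\ge1-\sum_{k\ge1}4^{-k}=2/3$.

Let $\varepsilon=(\log2)/(2R)$ and $\theta=1-\varepsilon\in(0,1)$. On the support of $\chi_k$ we have $\omega^\varepsilon\le2^{k+1}$. Thus
$$|f|\le\sum_{k\geq0}4^{-k}2^{k+1}\omega^\theta=4\omega^\theta.$$
So $f$ is a non-zero bounded functional on $B_\theta$. It vanishes on $B_1*J=J$. Since $B_1$ is dense in $B_\theta$, it vanishes on the left ideal of $B_\theta$ generated by $J$. ∎

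**Corollary 5.2.** *If every maximal left ideal of $B_1$ is finitely generated, then $r_1(a)=r_0(a)$ for all $a\in B_1$.*

*Proof.* Choose $\lambda$ in the spectrum of $a$ in $B_1$ with $|\lambda|=r_1(a)$. This is a boundary point of the spectrum, so $a-\lambda\delta_e$ is not left invertible. It therefore lies in a maximal left ideal, which is closed.

By Proposition 5.1, $a-\lambda\delta_e$ is not invertible in $B_\theta$ for some $\theta\in(0,1)$. Hence $r_1(a)\le r_\theta(a)$, and (7) gives $r_1(a)\le r_0(a)$. The reverse inequality holds because $\omega\ge1$. ∎

The exponential lower bound (14) below is due to White [W1, §§5–6]. We include a short proof of it.

**Proposition 5.3.** *Suppose that $G$ is infinite and that the augmentation ideal $J=\{a\in B_1:\sum_ga(g)=0\}$ is finitely generated. Then there is a finitely supported probability measure $\mu$ on $G$ with $r_1(\mu)>1$.*

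*Proof.* Finitely supported elements are dense in $J$, and the surjections form an open subset of the bounded operators $B_1^m\to J$. So the generators of $J$ may be taken to be finitely supported. They may then be replaced by the elements $\delta_s-\delta_e$ $(s\in S)$, for a finite symmetric set $S\subseteq G$.

For these generators, $(Tf)_s(g)=f(gs)-f(g)$, and $\ker T=J^\perp$ consists of the constant functions. The indicator function of the subgroup generated by $S$ lies in $\ker T$, so $S$ generates $G$. In (8), the difference $f-h$ is constant, and therefore
$$|f(g)-f(e)|\le2\kappa\,\omega(g)\|Tf\|_*\qquad(f\in X,\ g\in G).\tag{13}$$

Write $|g|$ for word length with respect to $S$. Each sphere $S_n=\{g:|g|=n\}$ is finite and non-empty. Put
$$\tau_n=\min_{S_n}\omega,\qquad \Sigma_n=\sum_{j<n}\tau_j,\qquad W=\max_S\omega.$$
For each $g\in S_{j+1}$ there is $s\in S$ with $gs\in S_j$, so $\tau_j\le W\tau_{j+1}$. Consequently the bounded function $f(g)=\Sigma_{\min\{|g|,n\}}$ satisfies $\|Tf\|_*\le W$.

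Apply (13) to this function at a point of $S_n$ where $\omega=\tau_n$. We get $\tau_n\ge c\,\Sigma_n$, where $c=1/(2\kappa W)$. Thus $\Sigma_{n+1}\ge(1+c)\Sigma_n$. As $\Sigma_1=1$, we obtain
$$\tau_n\ge c(1+c)^{n-1}\qquad(n\ge1).\tag{14}$$

Since $|S_{m+n}|\le|S_m||S_n|$, the limit $\gamma=\lim_n|S_n|^{1/n}\ge1$ exists. Choose $N\geq1$ with $|S_N|<((1+c)\gamma)^N$, and let $\mu$ be the uniform probability measure on $S_N$.

Every $g\in S_{Nn}$ is a product of $n$ elements of $S_N$, so $\mu^{*n}(g)\ge|S_N|^{-n}$. Therefore
$$\|\mu^{*n}\|_1=\sum_g\mu^{*n}(g)\,\omega(g)\ge|S_{Nn}|\,\tau_{Nn}\,|S_N|^{-n}.$$
Taking $n$th roots and using (14), we conclude that
$$r_1(\mu)\ge\frac{((1+c)\gamma)^N}{|S_N|}>1.\qquad∎$$

*Proof of Theorem B.* Suppose that $G$ is infinite and that every maximal left ideal of $B_1$ is finitely generated. The augmentation ideal is one of these ideals, so Proposition 5.3 gives a finitely supported probability measure $\mu$ with $r_1(\mu)>1=r_0(\mu)$. This contradicts Corollary 5.2. ∎

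## 6. Remaining questions

The algebra $A$ acts on a separable Hilbert space but is not norm separable: $I$ is uncountable, and $\|u_i-u_j\|\ge1$ for $i\ne j$. Our results do not decide the conjecture for separable Banach algebras, for all algebras $B(E)$, or for all monoid algebras $\ell^1(M)$. In view of Proposition 4.3, one can also ask whether finite generation of all maximal left ideals and all maximal right ideals forces finite dimension.
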